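\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\caa}{(\underline{CA},\underline{A})}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\hq}{/\!/}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}

\title{Free loop spaces of finite complexes and closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P35; Secondary 53C22, 57T05.}
\keywords{loop space, free loop space, Betti number, closed geodesic}

\begin{document}

\begin{abstract}
We prove that the free loop space of a simply connected finite complex has unbounded mod-$p$ Betti numbers if and only if the mod-$p$ cohomology of the complex needs at least two algebra generators. Consequently, a simply connected closed manifold whose integral cohomology ring is not generated by one element has infinitely many closed geodesics in every Riemannian or Finsler metric.
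\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a simply connected finite $CW$-complex, with based loop space $\Omega X$ and free loop space $LX$. Much of what is known about these spaces comes from product decompositions. Stanton \cite{St} showed that if $X$ is the moment-angle complex of a skeleton of a flag complex, then $\Omega X$ is a product of spheres and loop spaces of spheres. Stanton and Vylegzhanin \cite{SV} extended this to all moment-angle complexes after inverting finitely many primes, and Anick \cite{An} conjectured a related decomposition for every $X$ at almost all primes. A principal use of such decompositions is to measure growth, both of the torsion in $\pi_*(X)$ and of the homology of $LX$ (see \cite{HT}). They say least at small primes where there is torsion in homology. In this paper, we answer the basic growth question for $LX$ at every prime, with no decomposition assumed.

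The question comes from geometry. Gromoll and Meyer \cite{GM} showed that a simply connected closed manifold $M$ has infinitely many geometrically distinct closed geodesics, in any Riemannian metric, if the Betti numbers of $LM$ are unbounded. Any coefficient field may be used (see \cite{Z1,JM}). Vigu\'e-Poirrier and Sullivan \cite{VS} proved that the rational Betti numbers are unbounded exactly when $H^*(M;\mathbb{Q})$ needs at least two generators. This says nothing about, for example, rational homology spheres, and the corresponding statement in positive characteristic has been a long-standing problem. We prove it in general. Call a graded algebra \emph{monogenic} if it is generated by at most one element.

\begin{theorem}\label{main}
Let $X$ be a simply connected finite $CW$-complex and let $\F$ be a field. The sequence $\dim H_n(LX;\F)$ is bounded if and only if $H^*(X;\F)$ is monogenic.
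\end{theorem}

We single out two consequences. The first concerns closed geodesics.

\begin{corollary}\label{geodesics}
Let $M$ be a closed connected manifold with finite fundamental group, and suppose that the integral cohomology ring of its universal cover is not monogenic. Then every Riemannian or Finsler metric on $M$ has infinitely many geometrically distinct closed geodesics.
\end{corollary}

The excluded rings are those of the compact rank one symmetric spaces \cite{Ad}, \cite[Section 4.L]{Ha}. These spaces carry Finsler metrics with only finitely many closed geodesics \cite{Z2}, so the hypothesis cannot be weakened as a condition on the cohomology ring. We prove nothing about Riemannian metrics in the excluded case.

The second consequence concerns the polyhedral products of \cite{St}, now with $K$ arbitrary and with torsion allowed.

\begin{corollary}\label{poly}
Let $K$ be a simplicial complex on $[m]$ with no ghost vertices, and let $A_1,\dots,A_m$ be connected finite $CW$-complexes with $\widetilde H_*(A_i;\F)\neq0$. The Betti numbers of $L\caa^K$ over $\F$ are bounded if and only if either $K$ is a simplex, or $K$ has exactly one minimal non-face $I$ and $A_i$ is an $\F$-homology sphere for each $i\in I$.
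\end{corollary}

Several cases of Theorem~\ref{main} in characteristic $p$ are known. Ziller \cite{Z1} and McCleary and Ziller \cite{MZ} treated symmetric and homogeneous spaces, and Lambrechts \cite{La} treated connected sums. Halperin and Vigu\'e-Poirrier \cite{HV} proved the theorem when $X$ is formal over $\F_p$, or when $p$ is large relative to the dimension of $X$. McCleary \cite{Mc} proved the analogue for $\Omega X$. The closest result is that of Jones and McCleary \cite{JM}, who proved the theorem for closed manifolds which are \emph{elliptic at $p$}, meaning that $\dim H_n(\Omega X;\F_p)$ is bounded by a polynomial in $n$. Our contribution is the remaining case, where much more than unboundedness holds.

\begin{theorem}\label{nonelliptic}
Let $X$ be a simply connected finite $CW$-complex which is not elliptic at $p$. For every $\alpha<1$, there are infinitely many $n$ with
\[\dim H_n(LX;\F_p)>\exp(n^\alpha).\]
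\end{theorem}

The method also compares exponential growth. Define the \emph{growth rate} of a sequence $(x_n)$ to be $\limsup_n\frac1n\log\max(1,x_n)$.

\begin{theorem}\label{rate}
Let $X$ be a simply connected finite $CW$-complex. The sequences $\dim H_n(LX;\F_p)$, $\dim H_n(\Omega X;\F_p)$ and $\dim\pi_n(X)\otimes\F_p$ have the same growth rate.
\end{theorem}

The comparison of the last two sequences goes back to Henn \cite{He} and Iriye \cite{I} (see also \cite{Bu}). What is new in Theorem~\ref{rate} is the statement about $LX$.

The proof of Theorem~\ref{nonelliptic} has two independent parts. The first is algebraic. F\'elix, Halperin and Thomas \cite{FHT2} showed that the loop homology of a non-elliptic complex grows at least like $\exp(c\sqrt n)$. We need a bound of this type for the number of \emph{generators} of $H^*(\Omega X;\F_p)$, and we deduce one from the depth theorem of \cite{FHLT}. The second part compares $LX$ with the free loop space of the $m$-connected cover of $X$. Passing to this cover multiplies the Poincar\'e series by a factor controlled by the homotopy groups up to degree $m$. However, the free loop space of the cover has a large amount of homology coming from the homotopy groups up to degree $2m$. So if the homology of $LX$ is small, then the homotopy groups of $X$ grow slowly, which contradicts the first part. The use of Poincar\'e series of Eilenberg--MacLane spaces in this way goes back to Serre \cite{Se}.

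Section~\ref{sec:prelim} collects the estimates and known results that are needed. Section~\ref{sec:generators} gives the lower bound for the number of generators. Section~\ref{sec:covers} proves Theorems~\ref{nonelliptic} and~\ref{rate}, and Section~\ref{sec:applications} deduces Theorem~\ref{main} and its corollaries.

\section{Preliminary Material}\label{sec:prelim}

Fix a prime $p$ and let $k=\F_p$. Homology has coefficients in $k$ unless otherwise stated. From now on, $X$ is a simply connected finite $CW$-complex of dimension $d\geq2$. The letter $c$ denotes a positive constant, independent of $m$, $n$ and $t$, whose value may change from line to line.

\subsection{Poincar\'e series}
For a space $Y$ and $0<t<1$, let $b_n(Y)=\dim H_n(Y)$ and $P_Y(t)=\sum_n b_n(Y)t^n$, which may be infinite. If $F\to E\to Y$ is a homotopy fibration and $\pi_1(Y)$ acts trivially on $H_*(F)$, then the Serre spectral sequence gives $P_E(t)\leq P_Y(t)P_F(t)$. This will be used without comment.

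For fixed $j\geq1$ and $c'>0$, splitting the sum at $n=m^2$ gives
\begin{equation}\label{sum}
\sum_{n\geq0}\exp\big(c'\log^j(n+2)\big)e^{-n/m}\leq\exp(c\log^jm)\qquad(m\geq2).
\end{equation}

Let $a(t)$ be the Poincar\'e series of the mod-$p$ Steenrod algebra.

\begin{lemma}\label{EM}
The series $a(t)$ converges for $0<t<1$, and $a(e^{-1/m})\leq\exp(c\log^2m)$ for $m\geq2$. If $\pi$ is a finitely generated abelian group with $\dim\pi\otimes k=r$, then for $n\geq1$,
\[\log P_{K(\pi,n)}(t)\leq\frac{r\,t^n a(t)}{1-t}.\]
\end{lemma}

\begin{proof}
We have $a(t)\leq\prod_i(1-t^{d_i})^{-1}$, where the $d_i$ are the degrees of the Milnor generators. Each interval $[2^j,2^{j+1})$ contains at most two of the $d_i$. The quantity $-\log(1-e^{-d_i/m})$ is always at most $\log 2m$, and it is at most $2e^{-d_i/m}$ when $d_i\geq m$. This proves the first statement.

By the calculations of Serre and Cartan \cite{Se,Ca}, the number of algebra generators of $H^*(K(\pi,n))$ in degree $n+j$ is at most $r$ times the dimension of the Steenrod algebra in degree $j$. A generator of degree $i\geq1$ contributes at most $-\log(1-t^i)\leq t^i/(1-t)$ to the logarithm of the Poincar\'e series.
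\end{proof}

Let $p^{w_n}$ be the order of $\pi_n(S/p)$, where $S/p$ is the mod-$p$ Moore spectrum, and let $w(t)=\sum_nw_nt^n$. The following estimate is as in \cite{Bu}.

\begin{lemma}\label{stems}
The series $w(t)$ converges for $0<t<1$, and $w(e^{-1/m})\leq\exp(c\log^3m)$ for $m\geq2$.
\end{lemma}

\begin{proof}
By \eqref{sum}, it suffices to show that for $n\geq1$ the $E_2$-term of the Adams spectral sequence of the sphere has dimension at most $\exp(c\log^3(n+2))$ in stem $n$. In this stem it vanishes above filtration $n+c$, and it is a subquotient of the $E_1$-term of the May spectral sequence \cite[Sections 3.2 and 3.4]{Ra}. The latter is a tensor product of polynomial and exterior algebras on generators of positive filtration, of which at most $c\log^2(n+2)$ lie in stems at most $n$. So the dimension is at most $(n+c+1)^{c\log^2(n+2)}$.
\end{proof}

\subsection{Hopf algebras}
All Hopf algebras are graded, connected and of finite type over $k$. We use the following standard facts \cite{MM}, \cite[Chapter 12]{Mar}.
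\begin{enumerate}
\item A commutative Hopf algebra is, as an algebra, a tensor product of monogenic algebras. This is Borel's theorem.
\item A Hopf algebra is free as a left or right module over any sub-Hopf algebra.
\item A finite dimensional Hopf algebra $A$ with top degree $N$ is isomorphic as a left module to $\Sigma^N\Hom_k(A,k)$. In particular, it is self-injective.
\item If a commutative Hopf algebra is generated by primitive elements $x_i$, then its primitives are spanned by the powers $x_i^{p^j}$, $j\geq0$.
\end{enumerate}

\begin{lemma}\label{torbound}
Let $D$ be a commutative Hopf algebra such that $x^h=0$ for every homogeneous $x$ of positive degree, and let $K=D^*$. If the indecomposables of $D$ in degrees at most $n$ have dimension $g$, then
\[\sum_{j\leq n}\dim\Tor^K_{q,j}(k,k)\leq(1+hg)^q.\]
\end{lemma}

\begin{proof}
Filter $D$ by powers of its augmentation ideal. Then $\operatorname{gr}D$ is commutative and primitively generated, so by (4) its primitives in degrees at most $n$ have dimension at most $hg$. For the dual filtration, $\operatorname{gr}K=(\operatorname{gr}D)^*$ is commutative. By (1), it is a tensor product of monogenic algebras, at most $hg$ of which are generated in degrees at most $n$.

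For a monogenic algebra and $i\geq1$, the group $\Tor_i(k,k)$ has dimension at most one, and its internal degree is at least the degree of the generator. The K\"unneth theorem therefore gives the bound for $\operatorname{gr}K$. Filtering the bar construction gives it for $K$.
\end{proof}

\subsection{Loop homology of finite complexes}
Let $U=H_*(\Omega X)$ and $B=H^*(\Omega X)=U^*$. Fix a power $h$ of $p$ with $h\geq d$.

\begin{lemma}\label{height}
If $x\in B$ is homogeneous of positive degree, then $x^h=0$.
\end{lemma}

\begin{proof}
The Eilenberg--Moore filtration $F_0\subseteq F_1\subseteq\cdots$ of $B$ is exhaustive and is preserved by the Steenrod algebra \cite{Re}. The quotient $F_i/F_{i-1}$ is a subquotient of $(\Sigma^{-1}\widetilde H^*(X))^{\otimes i}$, so it lies between degrees $i$ and $i(d-1)$. Hence, if $x$ has degree $n$, then $x\in F_n$, and $F_n$ vanishes above degree $n(d-1)$. If $p$ and $n$ are both odd, then $x^2=0$. Otherwise $x^h$ is obtained from $x$ by Steenrod operations, so it is an element of $F_n$ of degree $nh>n(d-1)$.
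\end{proof}

The next result is the depth theorem of F\'elix, Halperin, Lemaire and Thomas \cite{FHLT}.

\begin{theorem}\label{depth}
There is an integer $s\geq0$ such that $\Ext^s_U(k,U)\neq0$. \qed
\end{theorem}

The final result is needed only in the elliptic case. Part (a) is from \cite{FHT1,FHT2} and part (b) is from \cite{Mc}.

\begin{theorem}\label{ellipticfacts}
\textup{(a)} If $X$ is elliptic at $p$, then $H^*(X)$ satisfies Poincar\'e duality, and $U$ is a finitely generated module over a central polynomial subalgebra $k[z_1,\dots,z_l]$.

\textup{(b)} If $H^*(X)$ is not monogenic, then the sequence $\dim U_n$ is unbounded. \qed
\end{theorem}

\section{Growth of generators in loop cohomology}\label{sec:generators}

\subsection{Setup}
Let $q_n$ be the dimension of the indecomposables of $B$ in degree $n$. This section proves the following.

\begin{proposition}\label{generators}
If $X$ is not elliptic at $p$, then $\sum_{i\leq n}q_i\geq\exp(n^{1/4})$ for infinitely many $n$.
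\end{proposition}

For $M\geq1$, let $B_M$ be the subalgebra of $B$ generated by the elements of degree less than $M$. It is a sub-Hopf algebra. By Lemma~\ref{height}, it is finite dimensional, and its top degree $N_M$ satisfies
\begin{equation}\label{top}
N_M\leq h\sum_{i<M}iq_i.
\end{equation}
Dually, $U_M=B_M^*$ is the quotient of $U$ by the normal sub-Hopf algebra $K_M=(B\hq B_M)^*$. The indecomposables of $B\hq B_M$ are those of $B$ in degrees at least $M$.

The idea is as follows. A non-zero class in $\Ext^s_U(k,U)$ gives a class in $\Ext^s_U(k,U_M)$ which lifts to $U_{2M}$. We show that such a lift forces one of the groups $\Ext^q_U(k,U_{2M})$, $q\leq s$, to contain a free module over a large algebra. Lemma~\ref{torbound} then converts this into a large supply of generators.

\subsection{A vanishing lemma}
Let $E=E_0\otimes\cdots\otimes E_s$, where each $E_i$ is a finite tensor product of finite dimensional monogenic graded commutative algebras. Let $\Lambda_i$ span the top degree of $E_i$, and let $\Lambda=\Lambda_0\cdots\Lambda_s$. We work with graded $E$-modules and suppress shifts of the internal degree. The next result is a form of the ghost lemma.

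\begin{lemma}\label{ghost}
Let $T$ be a cochain complex of $E$-modules with $H^q(T)=0$ for $q<0$. Suppose that $\Lambda_i$ annihilates $H^{s-i}(T)$ for $0\leq i\leq s$. Then for every morphism $\Phi\colon E\to T[s]$ in the derived category, the composite
\[k\xrightarrow{\ 1\mapsto\Lambda\ }E\xrightarrow{\ \Phi\ }T[s]\]
is zero.
\end{lemma}

\begin{proof}
Let $A_i$ be the quotient $E_i\otimes\cdots\otimes E_s$ of $E$, so that $A_0=E$ and $A_{s+1}=k$. Let $\iota_i\colon A_{i+1}\to A_i$ be the $E$-linear map $x\mapsto\Lambda_i\otimes x$. The composite $\iota_0\cdots\iota_s$ sends $1$ to $\Lambda$.

We claim that if $\Lambda_i$ annihilates a module $H$, then
\[\iota_i^*\colon\Ext^*_E(A_i,H)\to\Ext^*_E(A_{i+1},H)\]
is zero. Write $E=E_i\otimes E'$. Let $F$ be a free $E'$-resolution of $A_{i+1}$, and let $G$ be a free $E_i$-resolution of $k$ with $G_0=E_i$. Then $E_i\otimes F$ and $G\otimes F$ are free $E$-resolutions of $A_i$ and $A_{i+1}$. The map $\iota_i$ is covered by $\lambda\otimes1$, where $\lambda\colon G\to E_i$ is multiplication by $\Lambda_i$ on $G_0$ and is zero elsewhere. The image of $\lambda\otimes1$ lies in $\Lambda_i(E_i\otimes F)$, on which every $E$-linear map to $H$ vanishes. This proves the claim.

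We now show by induction on $i$ that $\Phi\iota_0\cdots\iota_{i-1}$ lifts to a morphism
\[\Phi_i\colon A_i\to(\tau^{\leq s-i}T)[s].\]
For $i=0$ this holds because $E$ is projective. Given $\Phi_i$, its composite with the map to $H^{s-i}(T)[i]$ is a class in $\Ext^i_E(A_i,H^{s-i}(T))$. By the claim, $\iota_i^*$ kills this class, so $\Phi_i\iota_i$ lifts to $(\tau^{\leq s-i-1}T)[s]$. Since $\tau^{\leq-1}T$ is acyclic, the case $i=s+1$ proves the lemma.
\end{proof}

\subsection{Producing generators}
By Theorem~\ref{depth}, we may fix a non-zero class $f\in\Ext^s_U(k,U)$, represented by a cocycle which raises internal degree by $\delta\in\Z$.

\begin{lemma}\label{step}
For all sufficiently large $M$, the number $R=\sum_{M\leq i<2M}q_i$ satisfies
\[2^{\lfloor R/(s+1)\rfloor}\leq\Big(1+h\sum_{2M\leq i\leq N_{2M}+|\delta|}q_i\Big)^s.\]
\end{lemma}

\begin{proof}
The group $\Ext^s_U(k,U)$ is dual to $\Tor^U_s(B,k)$, which is the colimit of the groups $\Tor^U_s(B_M,k)$. Hence the image of $f$ in $\Ext^s_U(k,U_M)$ is non-zero for all large $M$. Fix such an $M$.

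Let $E=(B_{2M}\hq B_M)^*$. This is a sub-Hopf algebra of $U_{2M}$, and $U_{2M}\otimes_Ek=U_M$. The Hopf algebra $B_{2M}\hq B_M$ vanishes in positive degrees below $M$ and is generated in degrees below $2M$. It is therefore primitively generated, and so $E$ is commutative. Moreover, the elements of $E$ in degrees $M,\dots,2M-1$ form an $R$-dimensional space of indecomposables. By Borel's theorem, $E$ is a tensor product of at least $R$ non-trivial monogenic algebras. Group these to write $E=E_0\otimes\cdots\otimes E_s$ with
\[\dim E_i\geq2^{\lfloor R/(s+1)\rfloor}\qquad(0\leq i\leq s).\]

Let $P\to k$ be a free resolution of left $U$-modules, and let $T=\Hom_U(P,U_{2M})$. Right multiplication makes $T$ a complex of $E$-modules. These modules are injective, since $U_{2M}$ is free over the self-injective algebra $E$. Hence morphisms $k\to T[s]$ in the derived category are the elements of $H^s(\Hom_E(k,T))$. Freeness also gives
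\[\Hom_E(k,U_{2M})=U_{2M}\Lambda\cong U_M,\]
under which $u\mapsto u\Lambda$ is the projection $U_{2M}\to U_M$. Therefore
\[H^s(\Hom_E(k,T))\cong\Ext^s_U(k,U_M).\]

Let $\varphi\in T^s$ be the cocycle of internal degree $\delta$ obtained from $f$. It defines a morphism $\Phi\colon E\to T[s]$. The composite of $\Phi$ with $1\mapsto\Lambda$ is the class of $\varphi\Lambda$, which is the image of $f$ in $\Ext^s_U(k,U_M)$. So this composite is non-zero.

The elements of internal degree at least $\delta$ form a subcomplex $T'\subseteq T$ of $E$-modules, and $\Phi$ factors through $T'[s]$. By Lemma~\ref{ghost}, there are $i$ and $x\in H^{s-i}(T')$ with $x\Lambda_i\neq0$. Every non-zero ideal of $E_i$ contains $\Lambda_i$, so $x$ generates a free $E_i$-module. Thus, with $q=s-i$,
\begin{equation}\label{lower}
\dim H^q(T')\geq2^{\lfloor R/(s+1)\rfloor}.
\end{equation}

Now write $K=K_{2M}$ and $N=N_{2M}$. As left $U$-modules,
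\[U_{2M}\cong\Sigma^N\Hom_k(U_{2M},k)\cong\Sigma^N\Hom_K(U,k).\]
Since $U$ is free over $K$, the part of $H^q(T)=\Ext^q_U(k,U_{2M})$ in internal degree $j$ is dual to $\Tor^K_{q,N-j}(k,k)$. Hence
\[\dim H^q(T')=\sum_{j\leq N-\delta}\dim\Tor^K_{q,j}(k,k).\]
By Lemma~\ref{height}, we may apply Lemma~\ref{torbound} to $D=B\hq B_{2M}$. Together with \eqref{lower} and $q\leq s$, this gives the result.
\end{proof}

\subsection{Conclusion of proof}

\begin{proof}[Proof of Proposition~\ref{generators}]
Let $R_j=\sum_{2^j\leq i<2^{j+1}}q_i$ and $\overline R_j=\max_{i\leq j}R_i$. If every $R_j$ were at most some constant $A$, then Lemma~\ref{height} would give $\dim B^n\leq h^{A(\log_2n+1)}$, and $X$ would be elliptic at $p$. Hence $\overline R_j\to\infty$.

Let $j$ be large, put $R=\overline R_j$, and choose $i\leq j$ with $R_i=R$. Then $i$ is also large, so Lemma~\ref{step} applies with $M=2^i$. By \eqref{top}, $N_{2M}\leq2^{i+2}hR$. So there is an integer $c_1$, independent of $j$, with
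\[N_{2M}+|\delta|<2^{\,i+c_1+\lceil\log_2R\rceil}.\]
Writing $j'=j+c_1+\lceil\log_2\overline R_j\rceil$, we obtain
\[2^{\lfloor R/(s+1)\rfloor}\leq\big(1+h(c_1+\lceil\log_2R\rceil)\overline R_{j'}\big)^s.\]
It follows that $s\geq1$, and that there is $\gamma>0$ such that $\overline R_{j'}\geq2^{\gamma\overline R_j}$ for all large $j$.

Choose $j_0$ large, and set $j_{\nu+1}=j_\nu'$ and $\rho_\nu=\overline R_{j_\nu}$. Then $\rho_{\nu+1}\geq2^{\gamma\rho_\nu}\geq\rho_\nu^2$, so $\log_2\rho_\nu$ at least doubles at each step. For large $\nu$ this gives
\[j_{\nu+1}\leq j_0+(\nu+1)(c_1+1)+2\log_2\rho_\nu\leq3\log_2\rho_\nu.\]
Put $n=2^{j_{\nu+1}+1}$, so that $n\leq2\rho_\nu^3$. Then, for large $\nu$,
\[\sum_{i\leq n}q_i\geq\rho_{\nu+1}\geq2^{\gamma(n/2)^{1/3}}\geq\exp(n^{1/4}).\qedhere\]
\end{proof}

\section{Free loop spaces of connected covers}\label{sec:covers}

Let $X_m$ be the $m$-connected cover of $X$. Write $\pi_n=\pi_n(X)$ and $r_n=\dim\pi_n\otimes k$, and let
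\[\sigma_m(t)=\sum_{n\leq m}r_nt^n.\]
We bound $P_{LX_m}(t)$ from above in terms of $\sigma_m(t)$, and from below in terms of $\sigma_{2m}(t)-\sigma_m(t)$.

\subsection{An upper bound}
Since $\pi_1(LX)\cong\pi_1(\Omega X)\cong\pi_2$ may be infinite, the first step needs a separate argument.

\begin{lemma}\label{cover}
Let $\widetilde L$ be the universal cover of $LX$. There is a constant $c_0\geq1$ such that $P_{\widetilde L}(t)\leq c_0P_{LX}(t)$ for $0<t<1$.
\end{lemma}

\begin{proof}
Filter $\pi_2$ by finitely many subgroups with cyclic quotients. It suffices to treat the covering $L''\to L'$ given by two consecutive subgroups. Let $g$ generate its group of deck transformations.

The map $L''\to X$ is a fibration whose fibre is a connected covering space of $\Omega X$. The transformation $g$ covers the identity of $X$. On the fibre it is a translation of a connected $H$-space, so it is homotopic to the identity. By the Serre spectral sequence, $(g-1)^{d+1}=0$ on $H_*(L'')$.

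Let $V$ be the mapping torus of $g$. By the Wang sequence, the cokernel of $g-1$ on $H_n(L'')$ embeds in $H_n(V)$. Hence $b_n(L'')\leq(d+1)b_n(V)$. If $g$ has infinite order then $V\simeq L'$, and otherwise $V$ is a principal circle bundle over $L'$. In either case, $P_{L''}(t)\leq2(d+1)P_{L'}(t)$.
\end{proof}

\begin{lemma}\label{upper}
For $m\geq2$ and $0<t<1$,
\[\log P_{LX_m}(t)\leq\log P_{LX}(t)+\log c_0+\frac{2a(t)}{t^2(1-t)}\,\sigma_m(t).\]
\end{lemma}

\begin{proof}
The space $LX_2$ is the homotopy fibre of
\[LX\to LK(\pi_2,2)\simeq K(\pi_2,2)\times K(\pi_2,1).\]
The second component is an isomorphism on fundamental groups, so there is a principal fibration $K(\pi_2,1)\to LX_2\to\widetilde L$. For $n\geq3$, there is a homotopy fibration
\[K(\pi_n,n-1)\times K(\pi_n,n-2)\to LX_n\to LX_{n-1}\]
with simply connected base. Now apply Lemmas~\ref{cover} and~\ref{EM}.
\end{proof}

\subsection{A lower bound}
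For $m\geq2$, let $\beta_m(t)=\sum_{j=m+1}^{2m}b_j(X_m)t^j$.

\begin{lemma}\label{lowerbound}
For $0<t<1$, we have $\log P_{LX_m}(t)\geq\frac12\beta_m(t)$.
\end{lemma}

\begin{proof}
Write $Y=X_m$. For $y\in\widetilde H^j(Y)$, pull $y$ back along the evaluation map $S^1\times LY\to Y$ and take the slant product with $[S^1]$. The resulting class in $H^{j-1}(LY)$ restricts to the cohomology suspension of $y$ in $H^{j-1}(\Omega Y)$. Since $Y$ is $m$-connected, the suspension is an isomorphism for $j\leq2m$. Hence the image of the algebra map $H^*(LY)\to H^*(\Omega Y)$ contains every class of degree less than $2m$.

The Hopf algebra $H^*(\Omega Y)$ has no decomposables in degrees less than $2m$. So in a Borel decomposition it has exactly $b_j(Y)$ generators of degree $j-1$, for $m<j\leq2m$. The square-free monomials in these generators are linearly independent, and they lie in the image of $H^*(LY)$. Therefore
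\[P_{LY}(t)\geq\prod_{j=m+1}^{2m}(1+t^{j-1})^{b_j(Y)}.\]
Finally, $\log(1+t^{j-1})\geq t^j/2$.
\end{proof}

\begin{lemma}\label{stable}
For $0<t<1$, we have $\sigma_{2m}(t)-\sigma_m(t)\leq w(t)\beta_m(t)$.
\end{lemma}

\begin{proof}
Let $m<n\leq2m$. By the Freudenthal theorem, $\pi_n\cong\pi_n^s(X_m)$, so $\pi_n\otimes k$ embeds in $\pi_n(X_m\wedge S/p)$. The Atiyah--Hirzebruch spectral sequence then gives $r_n\leq\sum_{j=m+1}^nb_j(X_m)w_{n-j}$. Multiply by $t^n$ and sum over $n$.
\end{proof}

\subsection{Growth of free loop homology}
Lemmas~\ref{upper}, \ref{lowerbound} and~\ref{stable} combine to give the following.

\begin{proposition}\label{doubling}
For $m\geq2$ and $0<t<1$,
\[1+\sigma_{2m}(t)\leq\frac{c\,a(t)w(t)}{t^2(1-t)}\Big(1+\sigma_m(t)+\log P_{LX}(t)\Big).\]
\end{proposition}

We also need to bound loop homology by homotopy. Borel's theorem, and Lemma~\ref{EM} applied to the Postnikov tower of $\Omega X$, give
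\begin{equation}\label{postnikov}
\sum_{i\geq1}q_i\log(1+t^i)\leq\log P_{\Omega X}(t)\leq\frac{a(t)}{t(1-t)}\sum_{n\geq2}r_nt^n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{nonelliptic}]
We may assume $0<\alpha<1$. Suppose that $b_n(LX)\leq\exp(n^\alpha)$ for all large $n$. Since $n^\alpha-n/2m\leq(2m)^{\alpha/(1-\alpha)}$ for all $n$, the quantity $\log P_{LX}(e^{-1/m})$ is bounded by a polynomial in $m$.

Let $S_m=1+\sum_{n\leq m}r_n$. At $t=e^{-1/m}$, we have $1+\sigma_m(t)\leq S_m$ and $1+\sigma_{2m}(t)\geq e^{-2}S_{2m}$. So Proposition~\ref{doubling} and Lemmas~\ref{EM} and~\ref{stems} give
\[S_{2m}\leq\exp(c\log^3m)\,S_m\qquad(m\geq2).\]
Iterating along the powers of $2$ shows that $r_n\leq\exp(c\log^4(n+2))$ for all $n$.

Now take $t=e^{-1/m}$ in \eqref{postnikov}. For $i\leq m$ we have $\log(1+t^i)\geq\log(1+e^{-1})$, so \eqref{sum} and Lemma~\ref{EM} give
\[\sum_{i\leq m}q_i\leq\exp(c\log^4m)\qquad(m\geq2).\]
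This contradicts Proposition~\ref{generators}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rate}]
Let $\tau$ be the minimum of $1$ and the radius of convergence of $\sum_nr_nt^n$. If $t<\tau$, then $P_{\Omega X}(t)$ is finite by \eqref{postnikov}, and hence so is $P_{LX}(t)\leq P_X(t)P_{\Omega X}(t)$.

Conversely, suppose that $P_{LX}(t)$ is finite for some $t<1$. By Proposition~\ref{doubling}, the ratio $(1+\sigma_{2m}(t))/(1+\sigma_m(t))$ is bounded in $m$. Then $\sigma_m(t)$ is bounded by a polynomial in $m$, so $t\leq\tau$. Thus for $\tau<t<1$, the series $P_{LX}(t)$ diverges, and so does $P_{\Omega X}(t)$. All three growth rates are therefore equal to $-\log\tau$.
\end{proof}

\section{Unbounded Betti numbers and closed geodesics}\label{sec:applications}

For closed manifolds, the elliptic case of Theorem~\ref{main} is the theorem of Jones and McCleary \cite{JM}, which uses the spectral sequence of \cite{CJY}. We include their argument in a form that applies to finite complexes.

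\begin{proposition}\label{elliptic}
If $X$ is elliptic at $p$ and $H^*(X)$ is not monogenic, then the sequence $b_n(LX)$ is unbounded.
\end{proposition}

\begin{proof}
Let $G$ be a topological group model for $\Omega X$. Conjugation on $C_*(G)$ defines a local system $\mathcal A$ of differential graded algebras on $X\simeq BG$, and $H_*(X;\mathcal A)\cong H_*(LX)$. The twisted cohomology $\mathbb H_*=H^{-*}(X;\mathcal A)$ is an algebra, and the skeletal filtration of $X$ gives a multiplicative spectral sequence
\[E^2=H^{-*}(X)\otimes U\ \Longrightarrow\ \mathbb H_*.\]
By Theorem~\ref{ellipticfacts}(a), $X$ has a mod-$p$ fundamental class, say of degree $D$. Cap product with a cycle representing it maps this spectral sequence to the Serre spectral sequence of $LX\to X$. On $E^2$ the map is Poincar\'e duality tensored with $U$, so $\mathbb H_n\cong H_{n+D}(LX)$.

Let $z_1,\dots,z_l$ be as in Theorem~\ref{ellipticfacts}(a). These classes are central in $E^2$. If a power $z$ of $z_i$ survives to $E^r$, then it is central there, and so $d^r(z^p)=pz^{p-1}d^r(z)=0$. Only finitely many pages have non-zero differentials, so there is a power $v$ of $p$ such that every $z_i^v$ is a permanent cycle. No differential hits $H^0(X)\otimes U$. Hence $k[z_1^v,\dots,z_l^v]$ embeds in $E^\infty$.

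If $l\leq1$, then $\dim U_n$ would be bounded, contrary to Theorem~\ref{ellipticfacts}(b). So $l\geq2$, and $\dim\mathbb H_n$ is unbounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Both conditions are unchanged by field extension, and the case $\F=\mathbb Q$ is proved in \cite{VS}. So we may take $\F=k$.

If $H^*(X)$ is monogenic, then $\Tor^{H^*(X)}(k,k)$ has bounded dimension in each total degree. By the Eilenberg--Moore spectral sequence, $b_n(\Omega X)$ is bounded. Hence so is $b_n(LX)\leq\sum_ib_i(X)b_{n-i}(\Omega X)$.

If $H^*(X)$ is not monogenic, apply Proposition~\ref{elliptic} when $X$ is elliptic at $p$, and Theorem~\ref{nonelliptic} when it is not.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{geodesics}]
A closed geodesic of $M$ is covered by only finitely many geometrically distinct closed geodesics of the universal cover. So we may assume that $M$ is simply connected.

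Suppose that $H^*(M;\F_p)$ is monogenic for every prime $p$. Its generator has degree at least $2$, so it is never non-zero in two consecutive degrees. Hence $H^*(M;\Z)$ is torsion free. The indecomposables of $H^*(M;\Z)$ are then free abelian in the lowest positive degree, and have total dimension at most one modulo every prime. So they form a cyclic group, and $H^*(M;\Z)$ is monogenic, contrary to the hypothesis.

By Theorem~\ref{main}, the Betti numbers of $LM$ are therefore unbounded over some $\F_p$. The result follows from the theorem of Gromoll and Meyer \cite{GM} and its extension to Finsler metrics by Matthias \cite{Mat}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{poly}]
The space $Z=\caa^K$ is a simply connected finite complex, so by Theorem~\ref{main} we must decide when $H^*(Z;\F)$ is monogenic. If $K$ is a simplex, then $Z$ is contractible. Otherwise, each minimal non-face $I$ gives a retract $Z_I$ of $Z$, namely the join of the $A_i$ with $i\in I$. This is a suspension with non-zero reduced cohomology. If $I$ is the only minimal non-face, then $Z\simeq Z_I$, and its cohomology is monogenic exactly when each $A_i$, $i\in I$, is an $\F$-homology sphere.

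Now suppose that $I\neq J$ are minimal non-faces and that $H^*(Z;\F)$ is monogenic. A non-trivial graded retract of a monogenic algebra is the whole algebra, so the composite $Z_I\to Z\to Z_J$ is an isomorphism in cohomology. However, this composite factors through the polyhedral product over the simplex $I\cap J$, which is contractible. This is a contradiction.
\end{proof}

\end{document}
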